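\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pst}{P_{\mathrm{st}}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\diam}{diam}

\title{Thin trees for all cuts with no loss in cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a point $x$ in the spanning tree polytope of a graph and arbitrary edge costs, we find in deterministic polynomial time a spanning tree that costs no more than $x$ and has $O(x(\delta(U)))$ edges in every cut $\delta(U)$. Equivalently, $x$ is a convex combination of trees that are $O(1)$-thin with respect to $x$.

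Klein and Olver obtained constant thinness for a laminar family of cuts, with a constant-factor loss in cost. Blauth and Zenklusen recently removed the loss for laminar families, and OpenAI obtained constant thinness for all cuts while keeping a loss. Achieving both at once was left open by Blauth and Zenklusen.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a connected multigraph and $x$ a point of its spanning tree polytope $\Pst(G)$. A spanning tree $T$ is \emph{$C$-thin with respect to $x$} on a family of cuts if $|T\cap\delta(U)|\le C\,x(\delta(U))$ for each cut $\delta(U)$ in the family. The strong thin tree conjecture (see \cite{AGMOS17}) asks for a tree that is $O(1)$-thin on all cuts. In network design $x$ is the solution of a linear program, and one also wants $T$ to be no more expensive than $x$. So a rounding theorem of this kind is judged by which cuts it controls and by how much cost it loses.

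\paragraph{Structured cut families.}
For singleton cuts, Singh and Lau \cite{SL15} lose nothing in cost and only an additive $1$ in each cut. For chains, Olver and Zenklusen \cite{OZ18} obtained constant thinness, and Linhares and Swamy \cite{LS16} obtained cost $(1+\gamma)c(x)$ with thinness $O(1/\gamma)$. Klein and Olver \cite{KO23} treated arbitrary laminar families, with cost below $5c(x)$ and thinness below $22$. Their cost factor can be lowered towards $2$ as the thinness grows. Blauth and Zenklusen \cite{BZ26} then obtained cost $c(x)$ and thinness $26$ for laminar families. Near-minimum cuts are handled, without costs, in \cite{KOY26}.

\paragraph{All cuts.}
Following the bounds of \cite{AGMOS17} and \cite{AO15}, which grow with $|V|$, two preprints of OpenAI \cite{OAI26a,OAI26b} prove the strong thin tree conjecture and give a polynomial-time algorithm. That algorithm loses a constant factor in cost. Blauth and Zenklusen \cite{BZ26} ask whether this loss can be avoided.

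\paragraph{Our results.}
We show that it can: constant thinness on all cuts is compatible with cost at most $c(x)$, in polynomial time. Neither the family of cuts nor the cost guarantee can be improved further. Our thinness constant is very large, so for laminar families the constants of \cite{KO23,BZ26} remain better. We do not use the theorems of \cite{OAI26a,OAI26b}, and so obtain another proof of the strong thin tree conjecture.

\paragraph{Other related work.}
Several of our ingredients come from earlier papers. The reduction in Section~\ref{sec:red} is that of \cite{BZ26}, which builds on \cite{LS16}. Lowering effective resistances by adding a graph with small cuts is due to Anari and Oveis Gharan \cite{AO15}, and Lemma~\ref{lem:crowd} is a version of their argument with hollowed balls. Repeated halving by the theorem of Marcus, Spielman and Srivastava \cite{MSS15} appears in \cite{HO14}. Preserving a tree packing through a halving by means of a second quadratic form is from \cite{OAI26a}. Our density threshold follows the idea behind the sublinear expanders of Koml\'os and Szemer\'edi \cite{KS94}. The potentials in Lemmas~\ref{lem:cap} and~\ref{lem:straight} resemble those used for light spanners \cite{CW18}. The sampling in Section~\ref{sec:prize} is in the spirit of quasi-uniform sampling and contention resolution \cite{Var10,CVZ14}.

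\section{Preliminaries and Results}

\subsection{Notation}

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. All inputs are rational, and all algorithms are deterministic.

A \emph{weighted graph} $W$ is a real vector indexed by the pairs of vertices of $V$. Edge multisets and vectors in $\mathbb R^E$ are regarded as weighted graphs. For a pseudometric $d$ on $V$, a set $U\subseteq V$ and a vector $z\in\mathbb R^V$, put
\[
W(d)=\sum_{uv}W_{uv}\,d(u,v),\qquad W(U)=\sum_{uv\in\delta(U)}W_{uv},\qquad W[z]=\sum_{uv}W_{uv}(z_u-z_v)^2 .
\]
Thus $W(U)$ equals $W[\mathbf 1_U]$, and it is the value of $W$ on the cut pseudometric of $U$. We write $B(v,r)=\{u\in V:d(u,v)\le r\}$. An \emph{end} is an edge together with one of its endpoints, and it is located at that endpoint. Powers of two may have negative exponents.

A \emph{hierarchy} is a laminar family $\cL$ containing $V$ and the singletons. The \emph{children} of a non-singleton $S\in\cL$ are its maximal proper subsets in $\cL$. The \emph{layer} of $S$ is the multigraph whose vertices are these children and whose edge set $E_S$ consists of the edges joining different children. As in \cite{KO23}, a spanning tree is \emph{$\cL$-aligned} if it contains a spanning tree of every layer. A point is $\cL$-aligned if it is a convex combination of such trees.

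In Sections~\ref{sec:aligned} and~\ref{sec:prize}, $k$ is an integer that is at least a sufficiently large absolute constant $k_*$, and
\[
\eps=2^{-\lfloor(\log_2k)/200\rfloor},\qquad K=\eps^{-3},\qquad J=K^3 .
\]
An edge $uv$ is \emph{good for $W$} if $(z_u-z_v)^2\le(12/K)\,W[z]$ for all $z$. In other words, its effective resistance in $W$ is at most $12/K$.

\subsection{Polyhedral and Spectral Background}

A multigraph has \emph{strength at least $\kappa$} if every partition of its vertices into $p$ parts is crossed by at least $\kappa(p-1)$ edges. For integral $\kappa$, this holds if and only if there are $\kappa$ disjoint spanning trees \cite{NW61,Tut61}, and these can be found in polynomial time. We use two further results.

\begin{theorem}[\cite{MSS15}; algorithm in \cite{EJ26}]\label{thm:mss}
Given vectors $v_e$ with $\sum_ev_ev_e^{\mathsf T}\preceq I$ and $\|v_e\|^2\le\gamma$, one can find in polynomial time signs $s_e$ with $\|\sum_es_ev_ev_e^{\mathsf T}\|\lesssim\sqrt\gamma$.
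\end{theorem}

\begin{theorem}[\cite{AGMOS17}, maximum entropy weights]\label{thm:ent}
Given a positive $y\in\Pst(G)$ and $\gamma>0$, one can find conductances $\lambda_e>0$ whose effective resistances $R_\lambda$ satisfy $\lambda_eR_\lambda(e)\le(1+\gamma)y_e$ for all $e$. The running time is polynomial in the input size and $1/\gamma$.
\end{theorem}

\begin{lemma}\label{lem:split}
For $i=1,2$ let $Q_i$ be a positive semidefinite quadratic form, and let $a_{e,i}$ ($e\in F$) be linear forms with $\sum_ea_{e,i}^2\le Q_i$ and $a_{e,i}^2\le\gamma Q_i$. In polynomial time we can split $F$ into two parts, each part $F'$ satisfying
\[
\Bigl|\sum_{e\in F'}a_{e,i}^2-\tfrac12\sum_{e\in F}a_{e,i}^2\Bigr|\lesssim\sqrt\gamma\,Q_i\qquad(i=1,2).
\]
\end{lemma}
\begin{proof}
Modulo its kernel, choose rational coordinates in which $Q_i$ is within a factor $4$ of the Euclidean form. Let $v_e$ concatenate the coefficient vectors of $a_{e,1}$ and $a_{e,2}$. Scale by a constant, apply Theorem~\ref{thm:mss}, and read off the two diagonal blocks.
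\end{proof}

The next lemma lets us work with one pseudometric at a time.

\begin{lemma}\label{lem:avg}
Consider a finite set of \emph{certificates}, each carrying a weighted graph $h$ and a vector $q$ of polynomial encoding length. Suppose that for every pseudometric $d$ and every $g\ge0$ we can find in polynomial time a certificate with $h(d)+g^{\mathsf T}q\le0$. Then we can find in polynomial time a distribution on certificates with $\E q\le0$ and $\E h(U)\le0$ for all $U\subseteq V$.
\end{lemma}
\begin{proof}
The pairs $(d,g)$ form a cone with polynomially many facets. The inequalities $h(d)+g^{\mathsf T}q\ge1$, one per certificate, have no common solution in this cone, and the hypothesis supplies a separation oracle. The ellipsoid method \cite{GLS88} finds an infeasible subsystem of polynomial size. By Farkas' lemma, some convex combination of its left-hand sides is nonpositive on the whole cone, and we find it by linear programming.
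\end{proof}

\begin{lemma}\label{lem:cluster}
Let $F$ be a multiset of edges of $d$-length at most $\ell$. Suppose each endpoint $u$ is assigned to a center $o(u)$ within distance $\rho$, and there are $N$ centers. Then we can compute an integral $W\ge0$ such that every edge of $F$ is good for $F+W$, and $W(d)\le2K\rho|F|+K^2N\ell$.
\end{lemma}
\begin{proof}
Let $W_0$ have weight $K$ on the pair $u\,o(u)$ for each end at $u$. Let $F^o$ arise from $F$ by moving all ends to their centers, so that $F^o[z]\le3(F+W_0)[z]$. The effective resistances of the edges of $F^o$ sum to at most $N$, so at most $KN$ of them exceed $1/K$. Every other edge $uv$ satisfies
\[
(z_u-z_v)^2\le3\bigl(W_0[z]+F^o[z]\bigr)/K\le12(F+W_0)[z]/K .
\]
Obtain $W$ from $W_0$ by adding weight $K$ on each exceptional edge.
\end{proof}

\subsection{Our Results}

\begin{theorem}[Main]\label{thm:main}
There is an absolute constant $C$ such that, given $x\in\Pst(G)$ and costs $c\in\mathbb Q^E$, we can find in polynomial time a spanning tree $T$ with
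\begin{enumerate}[i)]
\item $c(T)\le c(x)$, and
\item $|T\cap\delta(U)|\le C\,x(\delta(U))$ for every $U\subseteq V$.
\end{enumerate}
\end{theorem}

Since the costs may have either sign, the argument of Lemma~\ref{lem:avg}, applied to the vectors $\chi^T-x$ and the cone of all costs, gives the following.

\begin{corollary}
Every $x\in\Pst(G)$ can be written in polynomial time as a convex combination of spanning trees that are $C$-thin with respect to $x$ on all cuts.
\end{corollary}

\subsection{Proof Overview}

Theorem~\ref{thm:main} follows from the next two theorems. They supply, for all cuts, the two ingredients required by the framework of \cite{BZ26}.

\begin{theorem}[Aligned thin trees]\label{thm:aligned}
Given a hierarchy $\cL$ and an $\cL$-aligned point $y$, we can find in polynomial time an $\cL$-aligned tree $T$ in the support of $y$ with $T(U)\lesssim y(U)$ for all $U$.
\end{theorem}

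\begin{theorem}[Thin sets with large prize]\label{thm:prize}
There is an absolute constant $\alpha\in(0,1]$ with the following property. Let $T_0$ be a spanning tree, let $y,p\in\mathbb Q^E_{\ge0}$, and let $E$ be partitioned into groups $\Gamma$ with $y(\Gamma)\le2$. In polynomial time we can find $I\subseteq E$, with at most one edge in each group, such that $p(I)\ge\alpha\,p^{\mathsf T}y$ and $I(U)\lesssim y(U)+T_0(U)$ for all $U$.
\end{theorem}

For both theorems we replace $y$ by about $ky_e$ copies of each edge and halve repeatedly, with relative errors $O(\eps)$ whose sum is bounded. Lemma~\ref{lem:split} can halve any edges that are good for a graph whose cuts are not much larger than the original ones. In general not all edges can be made good \cite{AO15}, and the work lies in dealing with the rest.

For Theorem~\ref{thm:aligned} we refine the hierarchy until every layer expands. We then show that all but $\eps k$ edges \emph{of each layer} can be made good, however large the layer is. So few exceptions can simply be deleted. This requirement is convex, so the fixed-point argument of \cite{OAI26a} is not needed.

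For Theorem~\ref{thm:prize} the exceptions may carry all the prize. We show that they run along nearly straight paths in a light graph. These paths overlap so simply that random sampling, followed by a few deletions, halves them.

\section{Reduction to Aligned Trees and Prizes}\label{sec:red}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $y$ minimize $c(y)$ subject to $y\in\Pst(G)$ and $y\le x/\alpha$. Let $p\ge0$ be optimal dual multipliers for the constraints $y\le x/\alpha$. Both can be computed by the ellipsoid method. Then $y$ minimizes $c+p$ over $\Pst(G)$, and $p^{\mathsf T}x=\alpha\,p^{\mathsf T}y$.

Delete the edges outside the support of $y$. Let $\cL$ consist of the singletons and the components of the graphs $\{e:c_e+p_e\le t\}$, for $t\in\mathbb R$. Minimum spanning trees for $c+p$ are $\cL$-aligned, so $y$ is too. Every remaining edge lies in a minimum spanning tree, so all edges of a layer have the same weight. Hence every $\cL$-aligned tree has weight $(c+p)^{\mathsf T}y$. Let $T_0$ be given by Theorem~\ref{thm:aligned}.

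Every subgraph of a layer has a vertex of $y$-degree at most $2$. In each layer, repeatedly remove such a vertex and make its remaining edges a group. A set with at most one edge in each group is then a forest in every layer. Let $I$ be given by Theorem~\ref{thm:prize}, and extend it by edges of $T_0$ to an $\cL$-aligned tree $T$. Then $T(U)\le I(U)+T_0(U)\lesssim x(U)$, and
\[
c(T)=(c+p)^{\mathsf T}y-p(T)\le(c+p)^{\mathsf T}x-\alpha\,p^{\mathsf T}y=c(x).\qedhere
\]
\end{proof}

\section{Aligned Thin Trees via Expanding Layers}\label{sec:aligned}

Throughout this section $E$ is an edge multiset.

\subsection{Expanding layers}

Define the increasing functions
\[
\varphi(s)=k(s-1)-\eps k(\sqrt s-1),\qquad
\kappa(s)=\frac{\varphi(s)}{s-1}=k\Bigl(1-\frac{\eps}{\sqrt s+1}\Bigr).
\]
Call $(E,\cL)$ \emph{admissible} if every layer, with $s$ children say, has strength at least $\kappa(s)$, and any $s'\ge1$ of its children span at most $k(s'-1)$ edges. A union of $k$ disjoint aligned trees is admissible. A proper subset $Y$ of the children of a layer is \emph{dense} if $|Y|\ge2$ and $Y$ spans at least $\varphi(|Y|)$ edges.

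\begin{lemma}\label{lem:refine}
Given an admissible pair and a dense set, we can in polynomial time add a new set to $\cL$ and delete edges so that the pair remains admissible.
\end{lemma}
\begin{proof}
Inside the dense set $Y$, choose $Y'$ with $|Y'|\ge2$ maximizing the number of spanned edges divided by $|Y'|-1$. This ratio is at least $\kappa(|Y|)\ge\kappa(|Y'|)$, and by maximality it is a lower bound on the strength of $Y'$. Add the union of $Y'$ to $\cL$. The old layer is contracted, so it has fewer children and its strength does not decrease.

While some $s'$ children span more than $k(s'-1)$ edges, take a minimal such set and delete one of its edges. The set still has strength at least $k$. If it meets $j$ parts of a partition, merging these parts therefore removes at least $k(j-1)$ crossing edges, and the merged partition is unaffected by the deletion. So the strength bound is preserved. The required sets can be found by submodular minimization.
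\end{proof}

From now on $(E,\cL)$ is admissible, so each layer has at least $k/2$ disjoint spanning trees. A set is \emph{split} by $U$ if it meets both $U$ and $V\setminus U$. Let $\sigma_S(U)$ be the number of split children of $S$. The split sets of $\cL$, if there are any, form a rooted tree with $1+\sum_S(\sigma_S(U)-1)_+$ leaves. The layer of each leaf has at least $k/2$ edges in $\delta(U)$. Therefore
\begin{equation}\label{eq:tele}
k\sum_S(\sigma_S(U)-1)_+\le2E(U).
\end{equation}

A \emph{bundle} is the nonempty set of all edges joining two given children of a layer, so it has at most $k$ edges. For each bundle $b$, join every two of its $2|b|$ ends with weight $1/|b|$. Let $H$ be the sum of these graphs. If one of the two children is not split by $U$, the bundle contributes at most $2|b\cap\delta(U)|$ to $H(U)$. In any case it contributes at most $|b|$. The split children of $S$ span at most $k(\sigma_S(U)-1)_+$ edges, so \eqref{eq:tele} gives
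\begin{equation}\label{eq:H}
H(U)\le4E(U).
\end{equation}

Given $U$ and a layer, let $Y_1$ be the set of children incident to an edge of the layer with both endpoints in $U$. Define $Y_2$ in the same way for $V\setminus U$. Call $U$ \emph{harmless} if in no layer is $Y_1$ or $Y_2$ dense.

\begin{lemma}\label{lem:sep}
Let $U$ be harmless and $t\ge1$. Suppose that at least $t$ bundles of the layer of $S$ have an end in $U$, and at least $t$ have an end outside $U$. Then
\[
E_S(U)\ge t/2\qquad\text{or}\qquad E_S(U)+k(\sigma_S(U)-1)_+\ge\eps k\,t^{1/4}/15 .
\]
\end{lemma}
\begin{proof}
Suppose $E_S(U)<t/2$. Then more than $t/2$ bundles have an edge inside $U$, and likewise outside. So $s_i=|Y_i|$ satisfies $s_i\ge\max\{2,\sqrt t\}$. Assume $s_1\le s_2$. The children in $Y_1\cap Y_2$ are split. If $Y_2$ contains all children, then $\sigma_S(U)\ge s_1$ and the second inequality follows.

Otherwise each $Y_i$ spans fewer than $\varphi(s_i)$ edges. The layer has at least $s=s_1+s_2-\max\{1,|Y_1\cap Y_2|\}$ children, and hence at least $\varphi(s)$ edges. So
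\begin{align*}
E_S(U)&\ge\varphi(s)-\varphi(s_1)-\varphi(s_2)\\
&\ge-k(\sigma_S(U)-1)_++\eps k\bigl(\sqrt{s_1}+\sqrt{s_2}-\sqrt{s_1+s_2-1}-1\bigr).
\end{align*}
The last bracket increases with $s_2$, so it is at least $2\sqrt{s_1}-\sqrt{2s_1-1}-1$. This is at least $\sqrt{s_1}/15$ for every integer $s_1\ge2$.
\end{proof}

\subsection{Two ways to charge length}

Fix a pseudometric $d$ all of whose balls are harmless. Put $\Lambda=2^{90}$ and $m=300\Lambda$, so that $m\le\Lambda^{1.1}$.

\begin{lemma}\label{lem:cap}
There are numbers $w_S\ge0$ with $\sum_Sw_S\le3E(d)$ and the following property. Let $v\in V$, $R>0$ and $t\ge(400/\eps)^4$. Suppose that for all $r\in[R/4,R]$, at least $t$ bundles of the layer of $S$ have an end in $B(v,r)$ and at least $t$ have an end outside it. Then $w_S\gtrsim R\,t^{1/4}$.
\end{lemma}
\begin{proof}
Take an aligned tree $T$ with $T(d)\le2E(d)/k$, and let $T_S=T\cap E_S$. Define
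\[
a_S=T_S(d)+\sum_{A\text{ child of }S}\diam A-\diam S\ge0,\qquad w_S=E_S(d)+ka_S .
\]
The sum of the $a_S$ telescopes to at most $T(d)$, so $\sum_Sw_S\le3E(d)$.

Take two points of $S$ at distance $\diam S$, and the path in $T_S$ between their children. If two or more children on this path meet $B(v,R)$, we can jump from the first of them to the last at cost at most $2R$. So the diameters of all but two of the children meeting $B(v,R)$ sum to at most $a_S+2R$. A child $A$ is split by $B(v,r)$ only for $r$ in an interval of length at most $\diam A$. Hence
\[
\int_0^R\sigma_S(B(v,r))\,dr\le a_S+4R,\qquad\text{and also}\qquad\int_0^RE_S(B(v,r))\,dr\le E_S(d).
\]
One alternative of Lemma~\ref{lem:sep} holds for a set of radii of measure at least $3R/8$. If it is the first, then $w_S\ge3Rt/16$. If it is the second, put $\theta=\eps kt^{1/4}/15\ge24k$. Then $w_S\ge3R\theta/8-4kR\ge R\theta/5$, and $\eps k\ge1$.
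\end{proof}

\begin{lemma}\label{lem:crowd}
For finitely many powers of two $r$, let $C_r\subseteq V$ have pairwise distances greater than $r$. Suppose $E(B(z,r'))\ge\theta>0$ whenever $z\in C_r$ and $r'\in[r/4,r/2]$. Call $z\in C_r$ \emph{crowded} if at least $m$ points of $C_r$ lie within distance $3\Lambda r$ of $z$. Then
\[
\sum_rr\cdot|\{z\in C_r:z\text{ is crowded}\}|\lesssim E(d)/\theta .
\]
\end{lemma}
\begin{proof}
Losing a constant factor, assume that distinct values of $r$ differ by a factor of at least $4096\Lambda$. Map $V$ isometrically into a normed space, for instance by $v\mapsto d(v,\cdot)\in\ell_\infty^V$.

For each $r$, choose a maximal set of crowded points at pairwise distances greater than $6\Lambda r$, called leaders. Assign each point of $C_r$ that is within $6\Lambda r$ of a leader to a nearest leader. Let $n_r$ be the number of assigned points. All crowded points are assigned, and there are at most $n_r/m$ leaders. Give each assigned point the open annulus around it with radii $r/4$ and $r/2$. For a fixed $r$ these annuli are disjoint, and those of one leader lie in a ball of diameter $D_r=14\Lambda r$.

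We build a disjoint family of annuli, treating the values of $r$ in decreasing order. First trim each existing annulus by $D_r$ at both boundaries. If a leader's ball meets a trimmed annulus, it lies inside the untrimmed one, and so meets no other. Remove from that annulus the interval of radii occupied by the ball. This loses width at most $D_r$ and creates at most one more annulus. Then add the annuli of scale $r$.

At scale $r$ we lose width at most $D_r(n_r/m+4\sum_{r'>r}n_{r'})$. The total final width is therefore at least
\[
\sum_rn_rr\Bigl(\frac14-\frac{14}{300}-\frac{112}{4096}\Bigr)\ge\frac18\sum_rn_rr .
\]
For a final annulus with center $z$ and radii $a<b$, we have $\theta(b-a)\le\int_a^bE(B(z,r'))\,dr'$. An edge contributes to this integral at most the length of the part of its straight segment inside the annulus. The annuli are disjoint, so the integrals sum to at most $E(d)$.
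\end{proof}

\subsection{Counting separated ends}

The following is the central estimate.

\begin{lemma}\label{lem:count}
Let $g_S\ge0$ for each layer. For finitely many powers of two $\rho$, let $P_\rho$ be a set of ends at pairwise distances greater than $\rho$, each in a layer with $g_S\ge\rho$. Then
\[
\sum_\rho\rho|P_\rho|\lesssim J^{10}\sum_Sg_S+\frac{E(d)+H(d)}{J}.
\]
\end{lemma}
\begin{proof}
In each bundle, choose as \emph{anchor} an end minimizing the total distance to the other ends. By averaging, the distances of all ends to their anchors sum to at most $H(d)$. So the points of $P_\rho$ farther than $J\rho$ from their anchors contribute at most $2H(d)/J$ in total, and we discard them.

For each $\rho$ we remove the remaining points by the following process. Points not yet removed are \emph{alive}. Put $r_j=\Lambda^j\rho$. Step $j=0,1,\dots$ has three parts.
\begin{enumerate}[(1)]
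\item A layer \emph{retires} if one of its alive points has more than half of the layer's alive points within distance $r_j$. All its points are then removed.
\item Let $\mu(v)$ be the number of alive points within distance $r_j/4$ of $v$. Repeatedly choose as a \emph{center} an unclustered alive point $z$ with largest $\mu(z)$. Its \emph{cluster} consists of the unclustered alive points within distance $r_j$ of $z$.
\item In the same order, \emph{drop} a center and remove its cluster if at least $m$ earlier undropped centers lie within distance $3\Lambda r_j$.
\end{enumerate}
Every point is eventually removed.

A ball of radius $r_{j+1}$ meets at most $m$ undropped clusters of step $j$, since their centers are pairwise within $3\Lambda r_j$. By induction,
\begin{equation}\label{eq:inv}
\text{from step $j$ on, at most $m^j$ alive points lie within distance $r_j$ of any alive point.}
\end{equation}
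Moreover, the cluster of $z$ has at most $m\mu(z)$ points. For $j=0$ it is a singleton. For $j\ge1$ it is covered by at most $m$ clusters of step $j-1$, each of diameter at most $r_j/4$. If one of these meets it at $v$, then that cluster has at most $\mu(v)\le\mu(z)$ alive points.

\emph{Dropped points.}
Let $z$ be a center of step $j$, and let $U=B(z,r)$ with $r\in[r_j/4,r_j/2]$. Suppose the layer of $S$ has $\mu_S>0$ alive points within $r_j/4$ of $z$. It did not retire, so it has at least $\mu_S$ alive points outside $U$. A bundle has at most $2k$ ends, so Lemma~\ref{lem:sep} applies with $t=\max\{1,\mu_S/2k\}$. It gives
\[
E_S(U)+k(\sigma_S(U)-1)_+\ge(\mu_S/2k)^{1/4}/15 .
\]
Summing over layers and using \eqref{eq:tele}, we get $E(U)\gtrsim(\mu(z)/k)^{1/4}$. Also $E(U)\ge k/2$, since $\emptyset\ne U\ne V$. Taking the geometric mean,
\[
E(U)\gtrsim k^{3/8}\mu(z)^{1/8}.
\]

Fix $j$ and a power of two $M$ with $1\le M\le m^j$. Apply Lemma~\ref{lem:crowd}, letting $C_{\Lambda^j\rho}$ be the set of centers with $\mu(z)\ge M$ in step $j$ of the process for $\rho$. The dropped centers among them are crowded. So the dropped clusters of step $j$ with $M\le\mu(z)<2M$ contribute $O(E(d)k^{-3/8}M^{7/8}\Lambda^{-j})$ to $\sum_\rho\rho|P_\rho|$. Since $m^{7/8}\le\Lambda^{0.97}$, the sum over $M$ and $j$ is $O(E(d)k^{-3/8})=O(E(d)/J)$.

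\emph{Retired points.}
Suppose that, in the process for $\rho$, the layer of $S$ retires in step $j$ with $n$ points. The cases with $n\le J^{10}$ contribute at most $2J^{10}g_S$ in total, because $\rho\le g_S$. So let $n>J^{10}$.

Let $j_0$ be least with $\Lambda^{j_0}\ge2J$. Then $m^{j_0}\le J^2$. The points of a bundle lie within $2J\rho$ of each other, so by \eqref{eq:inv} each bundle has at most $J^2$ alive points from step $j_0$ on. By \eqref{eq:inv} again, $n\le2m^j$. Hence $j\ge j_0+2$ and $\Lambda^j\gtrsim n^{0.9}$.

More than $n/2$ of the points lie in a ball of radius $r_j$, and so are covered by at most $m^2$ clusters of step $j-2$. Thus some point $v$ of the layer has at least $n/2m^2$ of them within distance $r_{j-1}/4$. The layer did not retire in step $j-1$, so at least $n/2$ of its points alive at that time lie outside $B(v,r_{j-1})$. Lemma~\ref{lem:cap} now applies with $R=r_{j-1}$ and $t=n/(2m^2J^2)$. It gives $w_S\gtrsim\rho\,n^{0.9}(n/J^2)^{1/4}$, that is,
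\[
\rho n\lesssim w_SJ^{1/2}n^{-0.15}.
\]
Group the values of $\rho$ by the dyadic range containing $n$. Within a group, the sum of $\rho n$ is at most a constant times its largest term. Summing over the ranges above $J^{10}$ gives $O(w_S/J)$. Finally, $\sum_Sw_S\le3E(d)$.
\end{proof}

\subsection{Halving}

\begin{lemma}\label{lem:few}
Given an admissible pair, we can in polynomial time enlarge $\cL$ and delete edges, keeping the pair admissible, and find $W\ge0$ such that $W(U)\lesssim E(U)$ for all $U$ and all but $\eps k$ edges of each layer are good for $2(E+W)$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:avg}. Given $d$ and $g=(g_S)$, first test all $O(|V|^2)$ balls of $d$. If one is not harmless, apply Lemma~\ref{lem:refine} and start the whole computation again. This happens at most $|V|$ times, since $\cL$ is laminar and grows.

Otherwise, \emph{skip} each edge $e\in E_S$ with $d(e)>g_S$, and let $n_S$ be the number of edges skipped in $E_S$. Then $\sum_Sg_Sn_S\le E(d)$. For each power of two $\rho$, let $F_\rho$ be the set of unskipped edges with $K\rho\le d(e)<2K\rho$. Let $P_\rho$ be a maximal set of their ends at pairwise distances greater than $\rho$. Apply Lemma~\ref{lem:cluster} to $F_\rho$ with centers $P_\rho$. Let $W'$ be the sum of the resulting graphs, plus weight $K$ on each edge of length zero. All unskipped edges are good for $E+W'$, and $W'(d)\le2E(d)+2K^3\sum_\rho\rho|P_\rho|$. By Lemma~\ref{lem:count}, for an absolute constant $C_1$,
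\[
W'(d)-C_1(E+H)(d)+\sum_Sg_S(n_S-C_1J^{11})\le0 .
\]

Lemma~\ref{lem:avg} gives a distribution with $\E n_S\le C_1J^{11}$ for all $S$. By \eqref{eq:H}, $W=\E W'$ satisfies $W(U)\le5C_1E(U)$. In each layer at most $2C_1J^{11}\le\eps k$ edges are skipped with probability greater than $1/2$. Averaging the defining inequality shows that every other edge is good for $2(E+W)$.
\end{proof}

\begin{lemma}\label{lem:half1}
If $E$ contains $k$ disjoint $\cL$-aligned trees, we can find in polynomial time $E'\subseteq E$ that contains $(\frac12-O(\eps))k$ disjoint $\cL$-aligned trees and has $E'(U)\le(\frac12+O(\eps))E(U)$ for all $U$.
\end{lemma}
\begin{proof}
Keep only the $k$ trees and apply Lemma~\ref{lem:few}. A tree aligned with the enlarged hierarchy is also aligned with the original one. The good edges of each layer contain $k'=\lceil(1-2\eps)k\rceil$ disjoint spanning trees. Let $F$ be the union of these trees over all layers. In each layer apply Theorem~\ref{thm:ent} to the constant vector $1/k'$ on $F\cap E_S$, obtaining $\lambda_eR_\lambda(e)\le(1+\eps)/k'$.

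We apply Lemma~\ref{lem:split} to $F$. Let $Q_1(z)=(E+W)[z]$, with $a_{uv,1}=z_u-z_v$. Let $Q_2=\sum_{e\in F}a_{e,2}^2$, where $a_{e,2}$ is $\sqrt{\lambda_e}$ times the potential difference across $e$ in the disjoint union of the layers. (We may round so that $\sqrt{\lambda_e}$ is rational, at the cost of another factor $1+\eps$.) The hypotheses hold with $\gamma=O(\eps^2)$. Let $E'$ be either part. Taking $z=\mathbf 1_U$ in $Q_1$ gives the cut bound.

Consider a partition of a layer into $j$ parts. Modulo constants, the potentials that are constant on each part form a space of dimension $j-1$. Let $z_1,\dots,z_{j-1}$ be a $Q_2$-orthonormal basis of it. Then
\[
\sum_{e\in E'}\sum_ia_{e,2}(z_i)^2\ge\bigl(\tfrac12-O(\eps)\bigr)(j-1).
\]
Only crossing edges contribute, and each contributes at most $\lambda_eR_\lambda(e)\le(1+O(\eps))/k$. So every layer of $E'$ has strength at least $(\frac12-O(\eps))k$.
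\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aligned}]
Let $k$ be the larger of $k_*$ and the number of edges of $G$, and take $\lceil ky_e\rceil$ copies of each edge $e$. Every layer of this multiset $E$ has strength at least $k$. Also $E(U)\le2k\,y(U)$, since $y(U)\ge1$ for nontrivial cuts. Apply Lemma~\ref{lem:half1} repeatedly, each time replacing $k$ by $\lceil(\frac12-O(\eps))k\rceil$, until $k<k_*$. Each step multiplies $E(U)/k$ by at most $1+O(\eps)$. The values of $k$ decrease geometrically, so the values of $\eps$ have a bounded sum. At the end $E(U)\lesssim y(U)$ for all $U$, and we return any aligned tree in $E$.
\end{proof}

\section{Thin Sets with Large Prize via Straight Edges}\label{sec:prize}

In this section $F$ is an edge multiset, $T_0$ is a spanning tree whose edges are treated as distinct from those of $F$, and $\Delta=F+kT_0$.

\begin{lemma}\label{lem:straight}
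Given a pseudometric $d$, we can compute in polynomial time an integral $W\ge0$, a multigraph $Y$ on $V$, and a set of \emph{straight} edges of $F$, as follows. Each straight edge $e$ has a \emph{level}, a \emph{segment} (a path in $Y$) and two \emph{stubs} (pairs of vertices joining the endpoints of $e$ to the two ends of the segment). Moreover:
\begin{enumerate}[(a)]
\item Every edge of $F$ that is not straight is good for $F+W$.
\item $W(d)+\eps^{-1}X(d)+\sqrt k\,Y(d)\lesssim\Delta(d)$, where $X=\sum_{e\text{ straight}}(\mathrm{segment}(e)+2\,\mathrm{stubs}(e)-e)$.
\item Let $A(f,j)$ be the set of straight edges of level at least $j$ whose segments contain $f\in Y$. If $e$ is straight and has level $j$, then $A(f,j)$ takes only $O(K)$ values as $f$ ranges over the segment of $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the triangle inequality, each summand of $X$ is nonnegative on all pseudometrics. So we may add $\Delta(d)/(|F|+k|V|)$ to all distances between distinct vertices: this does not decrease the left side of (b), and at most doubles the right side. (If $d=0$, use the discrete metric.) Distances are now positive and have polynomially bounded ratios.

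Classify the edges of $F$ by $\lfloor\log_2d(e)\rfloor$ modulo $\lceil\log_2k\rceil$. We treat each residue separately, adding up the graphs $W$ and taking the disjoint union of the graphs $Y$. For a fixed residue, list the nonempty dyadic length classes as $F_1,F_2,\dots$, with lengths in $[\ell_j,2\ell_j)$ and $\ell_{j+1}\ge k\ell_j$. Edges of $F_j$ have level $j$. Let $Z_j$ consist of a fixed root vertex and the endpoints of the edges of level at least $j$.

\emph{A sequence of trees.}
Put $T_1=T_0$. Given a tree $T_j$ containing $Z_j$, we construct a tree $T_{j+1}\subseteq T_j\cup F_j$ that contains $Z_{j+1}$ and has all its leaves in $Z_{j+1}$. Write $\ell=\ell_j$ and $\rho=\ell/K$. An edge $f\in T_j$ has \emph{price} $d(f)$, and an edge $f\in F_j$ has price $(1+\eps)d(f)$. The \emph{nodes} of $T_{j+1}$ are the vertices of $Z_{j+1}$ and the vertices of degree at least three. They divide it into at most $2|Z_{j+1}|$ paths, called \emph{branches}.

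Start with the subtree of $T_j$ spanning $Z_{j+1}$. For vertices $a,b$ of the current tree, with $a$ not a node, let $P(a,b)$ be the tree path from $a$ towards $b$, stopped at the first node or at $b$. Suppose $T_j\cup F_j$ contains an $a$--$b$ walk of price less than $d(P(a,b))-\rho$. Then replace $P(a,b)$ by this walk and prune to a tree. This keeps $Z_{j+1}$ connected and lowers the price by more than $\rho$, so it happens polynomially many times. Let $T_{j+1}$ be the final tree.

Put $D_j=d(T_j\setminus T_{j+1})$ and $N_j=d(T_{j+1}\setminus T_j)$. The final price is at most $d(T_j)$, so $(1+\eps)N_j\le D_j$. Also $\sum_jD_j\le T_0(d)+\sum_jN_j$. With $Y=\bigcup_jT_j$, it follows that
\begin{equation}\label{eq:light}
\sum_jD_j\le Y(d)\le(1+1/\eps)\,T_0(d).
\end{equation}

\emph{Centers.}
Choose as centers a maximal set of endpoints of $F_j$ at pairwise $T_j$-distances greater than $4\rho$. Assign each endpoint $u$ to a center $o(u)$ within $T_j$-distance $4\rho$.

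A center $o$ is \emph{far} if its $T_j$-distance from every vertex of $T_{j+1}$ exceeds $\rho$. The first $\rho$ units of the $T_j$-paths from the far centers to the root are disjoint and lie in $T_j\setminus T_{j+1}$. So there are at most $D_j/\rho$ far centers.

For any other center $o$, let $\pi(o)$ be a vertex of $T_{j+1}$ nearest to it in $T_j$. The vertices $\pi(o)$ are more than $2\rho$ apart in $T_j$, and hence also in $T_{j+1}$, as edges of $F_j$ are longer than $2\rho$. Call $o$ \emph{regular} if $\pi(o)$ is at $T_{j+1}$-distance more than $10\ell$ from every node. All other centers, including the far ones, are \emph{singular}. There are $O(D_j/\rho+K|Z_{j+1}|)$ singular centers.

Suppose regular centers $o,o'$ are joined in $T_j\cup F_j$ by a walk of price $w\le6\ell$. Since no replacement is possible, $d(P(\pi(o),\pi(o')))\le w+3\rho<10\ell$. This path cannot reach a node, so
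\begin{equation}\label{eq:local}
\pi(o)\text{ and }\pi(o')\text{ lie on one branch, within distance }w+3\rho\text{ along it.}
\end{equation}
An edge $e=uv\in F_j$ gives a walk from $o(u)$ to $o(v)$ of price at most $(1+\eps)d(e)+8\rho\le3\ell$. Call $e$ straight if both centers are regular. Its segment is the part of the branch between $\pi(o(u))$ and $\pi(o(v))$, and its stubs join $u$ and $v$ to these vertices. The segment has length at most $(1+\eps)d(e)+11\rho$, and each stub has length at most $5\rho$. So $e$ contributes at most $2\eps\,d(e)$ to $X(d)$.

\emph{Proof of (a) and (b).}
Every other edge of $F_j$ has a singular center. Any two regular centers joined to the same singular center by edges of $F_j$ are linked by a walk of price at most $6\ell$. By \eqref{eq:local}, there are $O(K)$ of them. So the edges of $F_j$ that are not straight use $O(K^2(D_j/\ell+|Z_{j+1}|))$ centers. Lemma~\ref{lem:cluster} makes these edges good, using a graph of length
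\[
O\bigl(F_j(d)+K^4D_j+K^4\ell_j|Z_{j+1}|\bigr).
\]
We have $\sum_j\ell_j|Z_{j+1}|\lesssim T_0(d)+\sum_jF_j(d)/k$, because $\ell_j\le T_0(d)$ and $\ell_{j+1}\ge k\ell_j$. Summing over $j$ and the residues, and using \eqref{eq:light}, gives $W(d)\lesssim F(d)+K^5(\log k)T_0(d)\lesssim\Delta(d)$. The bound on $Y(d)$ also follows from \eqref{eq:light}.

\emph{Proof of (c).}
A segment of level $i>j$ is a path in the graph $G'=T_{j+1}\cup F_{j+1}\cup F_{j+2}\cup\cdots$. Each of its ends $\pi(o)$ either equals $o\in Z_{j+1}$ or has degree at least three in $G'$. In the latter case it has two edges in $T_{i+1}$, and a third on the $T_i$-path from $o$. The interior vertices of a branch of $T_{j+1}$ lie outside $Z_{j+1}$ and have degree two in $G'$. So a segment of higher level contains all edges of this branch or none. Along a segment of level $j$, the set $A(f,j)$ can therefore change only at the vertices $\pi(o)$ of level $j$, and the segment contains $O(K)$ of these.
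\end{proof}

\begin{lemma}\label{lem:half2}
Let $F$ be partitioned into groups and carry prizes $p\ge0$. In polynomial time we can find $F'\subseteq F$ with $p(F')\ge(\frac12-2\eps)p(F)$ such that, for all $U\subseteq V$ and all groups $\Gamma$,
\[
F'(U)\le\tfrac12F(U)+O(\eps)\Delta(U),\qquad|F'\cap\Gamma|\le\tfrac12|\Gamma|+O(\eps)(|\Gamma|+k).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:avg} there is a random output $\omega$ of Lemma~\ref{lem:straight}, with polynomial support, such that for all $U$,
\begin{equation}\label{eq:mix}
\E W(U)\lesssim\Delta(U),\qquad\E X(U)\lesssim\eps\Delta(U),\qquad\E Y(U)\lesssim\Delta(U)/\sqrt k .
\end{equation}
Let $F^s$ be the set of edges that are straight with probability greater than $1-\eps$, and let $F^g=F\setminus F^s$. We halve the two sets separately.

Each $uv\in F^g$ satisfies $(z_u-z_v)^2\le12\eps^2(F+\E W)[z]$. Apply Lemma~\ref{lem:split} to $F^g$, with $Q_1(z)=(F+\E W)[z]$ and $a_{uv,1}=z_u-z_v$. For the second form take $Q_2(\zeta)=\sum_\Gamma(|\Gamma|+k)\zeta_\Gamma^2$, with $a_{e,2}=\zeta_\Gamma$ for $e\in\Gamma$. Both parts satisfy the required bounds relative to $F^g$. Keep the one with the larger prize.

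Next, sample $R\subseteq F^s$ by including edges pairwise independently with probability $1/2$. Put $\tau=\eps\sqrt k$. Call a set $A\subseteq F$ \emph{overloaded} if $|R\cap A|>(\frac12+\eps)|A\cap F^s|+\tau$. By Chebyshev's inequality, this has probability at most $1/(16\eps\tau)$.

A straight edge $e$ of level $j$ is \emph{spoiled} in $\omega$ if $A(f,j)$ is overloaded for some $f$ in its segment. By (c), for fixed $\omega$ this has probability $O(K/\eps\tau)\le\eps^2$. Obtain $R'$ from $R$ by deleting each edge whose group is overloaded, and each edge with $\Pr_\omega[\text{spoiled}]>\eps$. By Markov's inequality, each edge of $F^s$ lies in $R'$ with probability at least $\frac12-2\eps$. Searching a sample space of polynomial size, we find an outcome with $p(R')\ge(\frac12-2\eps)p(F^s)$. The group bounds hold by construction.

It remains to bound the cuts. For fixed $\omega$, let $R_\omega$ be the set of straight unspoiled edges of $R$. Fix $f\in Y$, and let $n_f$ be the number of straight edges of $F^s$ whose segments contain $f$. Among the edges of $R_\omega$ whose segments contain $f$, take one of lowest level $j$. All of them lie in $A(f,j)$, which is not overloaded. So there are at most $(\frac12+\eps)n_f+\tau$ of them.

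An edge crosses $\delta(U)$ only if its segment or one of its stubs does. Hence, with sums over the straight edges of $F^s$,
\begin{align*}
R_\omega(U)&\le\sum_e\mathrm{stubs}(e)(U)+\bigl(\tfrac12+\eps\bigr)\sum_e\mathrm{segment}(e)(U)+\tau Y(U)\\
&\le\bigl(\tfrac12+\eps\bigr)F^s(U)+X(U)+\tau Y(U).
\end{align*}
Every edge of $R'$ lies in $R_\omega$ with probability at least $1-2\eps$. Taking expectations over $\omega$ and using \eqref{eq:mix}, we get $R'(U)\le\frac12F^s(U)+O(\eps)\Delta(U)$. Let $F'$ be the union of $R'$ and the part kept from $F^g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prize}]
Let $k$ be the least power of two that is at least $k_*$ and at least the number of edges of $G$. Let $F$ have $\lceil ky_e\rceil$ copies of each edge $e$, each with the prize and group of $e$. Then
\[
\Delta(U)/k\le y(U)+2T_0(U),\qquad(|\Gamma|+k)/k\le4,\qquad p(F)/k\ge p^{\mathsf T}y .
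\]
Apply Lemma~\ref{lem:half2} repeatedly, halving $k$ each time, until $k<k_*$. Each step multiplies the first two quantities by at most $1+O(\eps)$, and the third by at least $1-4\eps$. The values of $\eps$ have a bounded sum. So at the end $F(U)\lesssim y(U)+T_0(U)$, all groups have bounded size, and $p(F)\gtrsim p^{\mathsf T}y$. Let $I$ contain an edge of largest prize from each nonempty group.
\end{proof}

\section{Conclusion}

Theorem~\ref{thm:main} leaves the thinness constant to be determined, and we have made no attempt to optimize it. It cannot be less than $2$. Indeed, for $x\equiv2/n$ on the complete graph on $n$ vertices, the bipartition of any spanning tree is a cut with $n-1$ tree edges and $x$-value at most $n/2$.

Our decomposition of $x$ is also only fractional. We do not know whether every union of $k$ disjoint spanning trees can be partitioned into $k$ spanning trees, each containing an $O(1/k)$ fraction of every cut.

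\begin{thebibliography}{AGMOS17}
\small
\bibitem[AGMOS17]{AGMOS17} A.~Asadpour, M.~Goemans, A.~M\k{a}dry, S.~Oveis Gharan and A.~Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. \emph{Oper. Res.} 65, 2017.
\bibitem[AO15]{AO15} N.~Anari and S.~Oveis Gharan. Effective-resistance-reducing flows, spectrally thin trees, and asymmetric TSP. \emph{FOCS}, 2015.
\bibitem[BZ26]{BZ26} J.~Blauth and R.~Zenklusen. A framework for cost-preserving rounding with applications to laminar thin trees. arXiv:2611.18399, 2026.
\bibitem[CVZ14]{CVZ14} C.~Chekuri, J.~Vondr\'ak and R.~Zenklusen. Submodular function maximization via the multilinear relaxation and contention resolution schemes. \emph{SIAM J. Comput.} 43, 2014.
\bibitem[CW18]{CW18} S.~Chechik and C.~Wulff-Nilsen. Near-optimal light spanners. \emph{ACM Trans. Algorithms} 14, 2018.
\bibitem[EJ26]{EJ26} E.~Ezeunala and H.~Jiang. Kadison--Singer in deterministic polynomial time. arXiv:2609.17266, 2026.
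\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem[HO14]{HO14} N.~Harvey and N.~Olver. Pipage rounding, pessimistic estimators and matrix concentration. \emph{SODA}, 2014.
\bibitem[KO23]{KO23} N.~Klein and N.~Olver. Thin trees for laminar families. \emph{FOCS}, 2023. arXiv:2304.07674.
\bibitem[KOY26]{KOY26} N.~Klein, N.~Olver and Z.~S.~Yeoh. Thin trees for near minimum cuts. \emph{ICALP}, 2026. arXiv:2605.12669.
\bibitem[KS94]{KS94} J.~Koml\'os and E.~Szemer\'edi. Topological cliques in graphs. \emph{Combin. Probab. Comput.} 3, 1994.
\bibitem[LS16]{LS16} A.~Linhares and C.~Swamy. Approximating min-cost chain-constrained spanning trees: a reduction from weighted to unweighted problems. \emph{IPCO}, 2016.
\bibitem[MSS15]{MSS15} A.~Marcus, D.~Spielman and N.~Srivastava. Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem. \emph{Ann. of Math.} 182, 2015.
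\bibitem[NW61]{NW61} C.~St.~J.~A.~Nash-Williams. Edge-disjoint spanning trees of finite graphs. \emph{J. London Math. Soc.} 36, 1961.
\bibitem[OAI26a]{OAI26a} OpenAI. The strong thin tree conjecture. Preprint, \url{github.com/openai/math}, 2026.
\bibitem[OAI26b]{OAI26b} OpenAI. A polynomial-time construction of strong thin trees. Preprint, \url{github.com/openai/math}, 2026.
\bibitem[OZ18]{OZ18} N.~Olver and R.~Zenklusen. Chain-constrained spanning trees. \emph{Math. Program.} 167, 2018.
\bibitem[SL15]{SL15} M.~Singh and L.~C.~Lau. Approximating minimum bounded degree spanning trees to within one of optimal. \emph{J. ACM} 62, 2015.
\bibitem[Tut61]{Tut61} W.~T.~Tutte. On the problem of decomposing a graph into $n$ connected factors. \emph{J. London Math. Soc.} 36, 1961.
\bibitem[Var10]{Var10} K.~Varadarajan. Weighted geometric set cover via quasi-uniform sampling. \emph{STOC}, 2010.
\end{thebibliography}

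\end{document}
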